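\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\PMod}{\mathrm{PMod}}
\newcommand{\wh}{\widehat}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Superrigidity of Torelli, Handlebody, and Surface Braid Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a closed surface of genus at least ten, we prove that every injective homomorphism from a finite-index subgroup of its Torelli group or of a handlebody group to the mapping class group of any finite-type orientable surface is induced by an unbranched covering map. There is no restriction on the size of the target surface. The covering is already determined by the maps which push six fixed handles. We also show that irreducible injective homomorphisms from finite-index subgroups of surface braid groups, in genus at least six and with at least two strands, are induced by branched coverings. This gives a rigidity theorem for equivariant maps of arc complexes which does not need the dimension hypothesis of Shinkle \cite{Shinkle}.
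\end{abstract}

\section{Introduction}

Let $S$ and $S'$ be closed, connected, oriented surfaces with finite, possibly empty, sets of marked points $\mathscr P_S$ and $\mathscr P_{S'}$ whose complements have negative Euler characteristic. We write $S=S_{g,n}$ if $S$ has genus $g$ and $n$ marked points, and $\Mod(S)$ for its mapping class group. By a \emph{cover} we mean a branched covering $p:S'\to S$, possibly orientation-reversing, such that $\mathscr P_S$ contains the branch values and $p(\mathscr P_{S'})$. In particular, if $S$ has no marked points, then neither does $S'$, and $p$ is unbranched. A homomorphism $\rho$ from a subgroup $\Lambda<\Mod(S)$ to $\Mod(S')$ is \emph{induced by $p$} if, for each $f\in\Lambda$, the classes $f$ and $\rho(f)$ have representatives satisfying $p\circ\rho(f)=f\circ p$.

Ivanov \cite{Ivanov97} determined the automorphisms of the curve complex and deduced that isomorphisms between finite-index subgroups of $\Mod(S)$ come from homeomorphisms. Irmak--McCarthy \cite{IM} proved the corresponding theorem for the arc complex $\mathcal A(S)$. Shinkle \cite{Shinkle} showed that a finite subcomplex already detects the homeomorphism, for maps to any $\mathcal A(S')$ with $\dim\mathcal A(S')\le\dim\mathcal A(S)$. Hypotheses saying that $S'$ is not much larger than $S$ are found throughout the subject, and one reason is that covers give new maps when $S'$ is large \cite{ALS}. The expected analogue of Margulis superrigidity, which goes back to Mirzakhani (see \cite{AS}), is that homomorphisms between mapping class groups nevertheless come from operations on surfaces.

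We prove superrigidity, with an arbitrary target, for subgroups of infinite index. The \emph{Torelli group} $\mathcal I(S)$ of $S=S_{g,0}$ is the kernel of the action on $H_1(S;\Z)$. A \emph{handlebody group} $\mathcal H(S)$ consists of the mapping classes that extend over a fixed handlebody bounded by $S$.

\begin{theorem}\label{main}
Let $S=S_{g,0}$ with $g\geq 10$. Let $\Lambda<\Mod(S)$ be either a subgroup containing a finite-index subgroup of $\mathcal I(S)$, or a finite-index subgroup of $\mathcal H(S)$. Then for any surface $S'$ and any injective homomorphism
\[\rho:\Lambda\to\Mod(S'),\]
the surface $S'$ has no marked points and there is an unbranched cover $p:S'\to S$ which induces $\rho$. Moreover, $p$ is unique up to isotopy.
\end{theorem}

This determines which mapping class groups virtually contain these groups.

\begin{corollary}\label{embed}
Let $S=S_{g,0}$ with $g\geq10$, and let $\Lambda$ be $\mathcal I(S)$ or $\mathcal H(S)$. Some finite-index subgroup of $\Lambda$ embeds in $\Mod(S_{h,m})$ if and only if $m=0$ and $h-1$ is a positive multiple of $g-1$. Every such embedding takes pseudo-Anosov classes to pseudo-Anosov classes.
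\end{corollary}

The proof passes through the \emph{pure surface braid group} $P(S)$, the kernel of the map on the pure mapping class group $\PMod(S)$ which forgets all marked points. A subgroup of $\Mod(S')$, or a homomorphism onto it, is \emph{irreducible} if it preserves no nonempty multicurve.

\begin{theorem}\label{braid}
Let $S=S_{g,n}$ with $g\geq6$ and $n\geq2$, and let $B<P(S)$ have finite index. For any surface $S'$, every irreducible injective homomorphism $B\to\Mod(S')$ is induced by a cover $S'\to S$.
\end{theorem}

For arc complexes, we can therefore trade the dimension hypothesis of \cite{Shinkle} for equivariance.

\begin{corollary}\label{arcs}
Let $S$ and $B$ be as in Theorem \ref{braid} and let $S'$ be any surface with marked points. Suppose $\lambda:\mathcal A(S)\to\mathcal A(S')$ is an injective simplicial map which is equivariant under an irreducible homomorphism $\rho:B\to\Mod(S')$. Then $\rho$ is induced by a cover $p$, and for every arc $a$ with distinct endpoints, $\lambda(a)$ lies in the preimage under $p$ of a regular neighborhood of $a$.
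\end{corollary}

As in \cite{AL,Shinkle}, a finite configuration produces the map of surfaces, and a connectivity argument does the rest. A \emph{handle} is an embedded one-holed torus, and a \emph{triple} is a set of three disjoint handles. For a triple $\alpha$, let $B_\alpha<\Mod(S)$ be the group obtained by pushing its handles around the rest of $S$; see Section \ref{general}.

\begin{theorem}\label{six}
Let $S=S_{g,0}$ with $g\geq10$, and let $\alpha$ and $\beta$ be disjoint triples. Suppose $\Lambda<\Mod(S)$ contains finite-index subgroups of $B_\alpha$ and $B_\beta$. If $\Lambda$ embeds in $\Mod(S')$, then $S'$ has no marked points and is an unbranched cover of $S$.
\end{theorem}

\begin{remark}
Injectivity cannot be weakened to having infinite image, because $\mathcal I(S)$ surjects onto $\Z$. Theorem \ref{braid} fails for $n=1$, because $P(S_{g,1})$ is isomorphic to a finite-index subgroup of $P(S_{2,1})$. Without equivariance, simplicial embeddings in large complexes need not be geometric at all: the curve graph has finite chromatic number \cite{BBF}, and one can send each color class injectively to the curves in a handle of its own. We do not claim that our genus bounds are sharp.
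\end{remark}

Rigidity of Torelli groups within a fixed surface is due to Farb--Ivanov \cite{FI}, Brendle--Margalit \cite{BM}, and Kida \cite{Kida}, and that of surface braid groups to Kida--Yamagata \cite{KY}. Hensel \cite{Hensel} proved the handlebody case of Theorem \ref{main} for $S'=S$ and gave examples with larger targets. Chen--Salter \cite{CS} proved that the Birman sequence does not split over a finite-index subgroup of $\mathcal I(S)$; for $g\geq10$ this also follows from Corollary \ref{embed}. For maps between different surfaces, Shackleton \cite{Shackleton} treats finite-index subgroups of $\Mod(S)$ when the complexity does not increase. Aramayona--Souto \cite{AS} and De Pool \cite{DP} treat the whole group $\PMod(S)$ for target genus up to $2g-1$ and $6\cdot2^{g-4}$, respectively, and De Pool--Souto \cite{DPS} treat holomorphic maps of moduli spaces in the latter range. We know of no earlier classification with unrestricted target for the groups considered here.

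Several ideas in the proof are borrowed. Handle-pushing subgroups are the main tool in \cite{CS}, following Mess. We control Dehn twists as Bridson does \cite{Bridson}, and we obtain holomorphic maps from the theorem of Daskalopoulos--Mese \cite{DM}. The obstruction in Lemma \ref{nonzero} was found by Keel \cite{Keel} in his work on semiampleness. The end of Section \ref{holomorphic} uses Kra's observation that periods detect the Teichm\"uller metric in abelian directions \cite{Kra}. It also uses an equimeasurability argument of the kind introduced by Rudin \cite{Rudin} and applied to Teichm\"uller spaces by Markovic \cite{Markovic} and Benirschke--Serv\'an \cite{BS}.

\section{Covers and Holomorphic Families}

Curves are simple and essential, and are considered up to isotopy. We write $T_c$ for the Dehn twist about $c$. A \emph{multitwist} is a product, possibly trivial, of powers of twists about disjoint curves. The \emph{pieces} of a multicurve are the components of the surface cut along it. If $W$ is a piece, $\wh W$ is obtained by collapsing each boundary circle to a marked point. The \emph{action on $W$} of a group preserving $W$ is its homomorphism to $\Mod(\wh W)$. A subgroup is \emph{sufficiently large} if it contains two independent pseudo-Anosov classes. Let $\Mod_3(S)$ be the finite-index subgroup acting trivially on $H_1(S\setminus\mathscr P_S;\Z/3)$.

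We record three results for later reference.

\begin{theorem}\label{ivanov} (\cite{Ivanov92}, \cite{MP}).
\begin{enumerate}
\item[(a)] The group $\Mod_3(S)$ is torsion-free. If one of its elements preserves a multicurve, then it preserves each curve, each side of each curve, and each piece, and its action on each piece is trivial or has infinite order.
\item[(b)] Every $H<\Mod_3(S)$ has a canonical invariant multicurve, on each piece of which $H$ acts either trivially or as an infinite irreducible group.
\item[(c)] An infinite irreducible subgroup of $\Mod(S)$ contains a pseudo-Anosov class, and is virtually cyclic or sufficiently large. A sufficiently large subgroup has finite centralizer, and its infinite normal subgroups are sufficiently large.
\end{enumerate}
\end{theorem}

We call the pieces in (b) with nontrivial action the \emph{active pieces} of $H$. Suppose $H$ acts as an infinite irreducible group on a piece $W$ of some invariant multicurve. By (c), no $H$-invariant curve or arc meets $W$ essentially. Applying this both to $W$ and to the active pieces, we see that $W$ is itself an active piece.

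Let $\T(S)$ denote Teichm\"uller space. Its Teichm\"uller metric is its Kobayashi metric, by Royden's theorem, and dominates a multiple of the Weil--Petersson metric. The Weil--Petersson completion $\overline\T(S)$ is CAT(0), and its quotient by $\Mod(S)$ is the Deligne--Mumford compactification. A geodesic from a point of $\T(S)$ stays in $\T(S)$ except possibly at its other endpoint. See \cite{Wolpert} for these facts about $\overline\T(S)$.

\begin{theorem}\label{families} (\cite{Shiga}, \cite{IS}; see also \cite{DPS}).
Let $Z$ be a connected smooth quasi-projective variety. Suppose $\rho:\pi_1(Z)\to\Mod(S')$ admits a nonconstant equivariant holomorphic map $F:\widetilde Z\to\T(S')$.
\begin{enumerate}
\item[(a)] The image of $\rho$ is infinite and irreducible.
\item[(b)] $F$ is the only $\rho$-equivariant holomorphic map. In particular, the image of $\rho$ has finite centralizer.
\item[(c)] For fixed $Z$ and $S'$, there are finitely many such $\rho$ up to conjugacy.
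\end{enumerate}
\end{theorem}

The original statements concern $\dim Z=1$. The general case follows by restricting to smooth curves in $Z$ whose fundamental groups surject onto $\pi_1(Z)$; such curves pass through a general point.

\begin{theorem}\label{harmonic} (\cite{DM}, Corollary 1.3).
Let $Z$ be a complete K\"ahler manifold of finite volume with finitely generated fundamental group. Suppose $\rho:\pi_1(Z)\to\Mod(S')$ has sufficiently large image and admits an equivariant map $\widetilde Z\to\T(S')$ of finite Weil--Petersson energy. Then there is an equivariant pluriharmonic map $\widetilde Z\to\T(S')$. If its real rank is at least three somewhere, it is holomorphic or antiholomorphic.
\end{theorem}

Next, recall the transfer. If $G'$ is a normal subgroup of finite index in $G$ and $h:G'\to\R$ is a homomorphism, then the average $\bar h$ of the $G$-conjugates of $h$ extends to a homomorphism on $G$. This gives the following (cf \cite{Bridson}).

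\begin{lemma}\label{central}
Let $z$ be a central element of $G$ which has finite order in $H_1(G;\Z)$. Let $G'<G$ have finite index and contain $z^k$. Then any homomorphism $\rho:G'\to\Mod_3(S')$ takes $z^k$ to a multitwist.
\end{lemma}

\begin{proof}
Otherwise $\rho(z^k)$ is pseudo-Anosov on some piece of its canonical multicurve. Replacing $k$ by a multiple, we may assume $G'$ is normal. The group $\rho(G')$ preserves this piece and scales its unstable measured foliation. The logarithm of the scaling factor is a homomorphism $h$ with $\bar h(z^k)=h(z^k)\neq0$, a contradiction.
\end{proof}

For a subsurface $V$, let $G_V$ be its mapping class group relative to the boundary and the marked points. If $V$ has genus at least two, then $H_1(G_V;\Z)$ is finite \cite[Section 5.1]{FM}.

Two covers $p$ and $p'$ are \emph{isotopic} if $p'=p\circ h$ with $h$ isotopic to the identity. Pulling back complex structures by $p$ defines a map $F_p:\T(S)\to\T(S')$, equivariant under any homomorphism induced by $p$. If $p$ preserves orientation, then $F_p$ is holomorphic, and its coderivative is the trace $p_*$ on quadratic differentials. The other case reduces to this one by reversing the orientation of $S'$.

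\begin{lemma}\label{unique}
Let $S$ have genus $g\geq3$. Let $K$ have finite index in the kernel of the map on $\PMod(S)$ which forgets some of the marked points. Suppose $\rho:K\to\Mod(S')$ has infinite image and is induced by a cover $p$. Then $\rho$ is irreducible. If $\rho$ is also induced by a cover $p'$ with the same effect on orientation as $p$, then $p$ and $p'$ are isotopic.
\end{lemma}

\begin{proof}
We may assume that both covers preserve orientation. The quotient by $K$ of a fiber of the forgetful map of Teichm\"uller spaces is a finite cover of a configuration space. The maps $F_p$ and $F_{p'}$ are nonconstant on each fiber, since $\rho(K)$ is infinite. By Theorem \ref{families}, $\rho$ is irreducible and $F_p=F_{p'}$.

After an isotopy, $p$ and $p'$ are thus holomorphic maps between the same Riemann surfaces $C'\to C$, and $p_*=p'_*$. Let $g'$ be the genus of $C'$. For a general $x\in C$, the set $E=p^{-1}(x)\cup p'^{-1}(x)$ has at most $2(g'-1)/(g-1)<2g'-2$ points. By Riemann--Roch, holomorphic quadratic differentials take arbitrary values on $E$. Equality of the traces at $x$ forces $p^{-1}(x)=p'^{-1}(x)$, so $p=p'$.
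\end{proof}

\section{The Holomorphic Case}\label{holomorphic}

In this section we establish the criterion that we will use to recognize covers.

\begin{prop}\label{criterion}
Let $S$ have genus $g\geq6$, let $\Gamma<\Mod(S)$ have finite index, and let $F:\T(S)\to\T(S')$ be holomorphic and equivariant under $\rho:\Gamma\to\Mod(S')$. Suppose that a power of the twist about some nonseparating curve has image of infinite order. Then $F=F_p$ for a cover $p$, and $p$ induces $\rho$ on a finite-index subgroup of $\Gamma$.
\end{prop}

We will orient the curves that appear in the images of twists and add them up to get a map $H_1(S;\Z)\to H_1(S';\Z)$. After showing that this map is nonzero, we recover $p$ from its effect on holomorphic one-forms. Marked points are ignored in homology.

Shrinking $\Gamma$, assume that it is normal in $\Mod(S)$, that $\Gamma<\Mod_3(S)$, and that $\rho(\Gamma)<\Mod_3(S')$. Fix $k\geq1$ with $T_c^k\in\Gamma$ for all $c$.

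For a multicurve $\sigma$, consider the part of $\overline\T(S)$ where only curves of $\sigma$ are pinched. Let $Q(S,\sigma)$ be its quotient by the twists about these curves. This is a complex manifold which provides orbifold charts for the Deligne--Mumford compactification \cite{HK}. The loci $D_c$ where $c\in\sigma$ is pinched form a normal crossing divisor, and we choose signs so that $T_c$ is the monodromy around $D_c$. The conormal bundle of $D_c$ is canonically $L_{c^+}\otimes L_{c^-}$, the product of the cotangent lines to the two branches at the node. Dividing only by the $k$th powers of the twists gives a manifold $Q^k(S,\sigma)$, branched to order $k$ over each $D_c$. We also write $D_c$ for the reduced divisors in $Q^k(S,\sigma)$.

\begin{lemma}\label{boundary}
For each curve $c$ there is a multicurve $\phi(c)$, possibly empty, such that
\[\rho(T_c^k)=\prod_{\gamma\in\phi(c)}T_\gamma^{m(c,\gamma)},\qquad m(c,\gamma)>0.\]
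Put $m(c,\gamma)=0$ for all other $\gamma$, and $\phi(\sigma)=\bigcup_{c\in\sigma}\phi(c)$. Then $F$ induces a holomorphic map $\wh F:Q^k(S,\sigma)\to Q(S',\phi(\sigma))$ with $\wh F^*D_\gamma=\sum_{c\in\sigma}m(c,\gamma)D_c$.
\end{lemma}

\begin{proof}
Let $x\in Q^k(S,\sigma)$ be a point where the curves $\sigma_0\subseteq\sigma$ are pinched. Let $O$ be a small polydisc about $x$ and $O^*$ the complement of the divisor in $O$. By the comparison of metrics above, $\T(S')/\Mod_3(S')$ is hyperbolically embedded in the compact complex space $\overline\T(S')/\Mod_3(S')$. A holomorphic map from the complement of a normal crossing divisor to such a space extends to a map to the compactification \cite{Kiernan}. So the map induced by $F$ on $O^*$ extends over $O$.

After shrinking $O$, a component of the preimage of $O^*$ in $\T(S)$ is therefore sent into a small neighborhood of a point $y\in\overline\T(S')$ lying over the image of $x$. We take this neighborhood to be precisely invariant under the stabilizer of $y$ in $\Mod_3(S')$. That stabilizer consists of multitwists about the multicurve $\sigma'$ pinched at $y$, and it contains $\rho(T_c^k)$ for $c\in\sigma_0$. We obtain a map from $O^*$ to a bounded chart of $Q(S',\sigma')$, which extends holomorphically over $O$.

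For $\gamma\in\sigma'$, a local equation of $D_\gamma$ pulls back to a function with no zeros on $O^*$. Its order along $D_c$ is its winding number, which is the exponent of $T_\gamma$ in $\rho(T_c^k)$. So these exponents are nonnegative. The function vanishes at $x$, so at least one is positive. Hence $\sigma'=\phi(\sigma_0)$, and the local extensions give $\wh F$.
\end{proof}

In particular, $\wh F$ restricts to an equivariant holomorphic map $\prod_V\T(\wh V)\to\prod_W\T(\wh W)$, where $V$ and $W$ range over the pieces of $\sigma$ and $\phi(\sigma)$. Let $\Gamma_V<G_V$ be the preimage of $\Gamma$. Applying Theorem \ref{families} to one factor at a time, we find that $\Gamma_V$ acts on each $W$ either trivially or as an infinite irreducible group with finite centralizer. Let $Y(V)$ be the union of the pieces of the second kind. These are the active pieces of $\rho(\Gamma_V)$, so $Y(V)$ depends only on $V$ and not on $\sigma$. The groups of distinct pieces of $\sigma$ commute, so each $W$ belongs to $Y(V)$ for at most one $V$.

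From now on, we use only multicurves on $S$ in which each curve borders two different pieces. Call a piece \emph{large} if its genus is at least two.

\begin{lemma}\label{sides}
Let $V$ be a piece of $\sigma$ and let $\gamma\in\phi(\partial V)$. If $V$ is large, then some side of $\gamma$ lies in $Y(V)$. If $V$ is a two-holed torus without marked points, then either some side of $\gamma$ lies in $Y(V)$, or $\gamma\in\phi(z)$ for a nonseparating curve $z$ of $V$.
\end{lemma}

\begin{proof}
Suppose $\Gamma_V$ acts trivially on the pieces on both sides of $\gamma$. The amount of twisting about $\gamma$ is then a homomorphism $h:\Gamma_V\to\Z$, and $h(T_z^k)=m(z,\gamma)$ for each curve $z$ in $V$ or $\partial V$. Boundary twists are central, so $\bar h$ is nonnegative on all of them and positive on at least one. This is impossible if $V$ is large. In the second case, the chain relation writes the product of the two boundary twists as a product of twists about nonseparating curves of $V$. So $\bar h$ is nonzero on one of these, and $h$ is nonzero on the $k$th power of one of its conjugates.
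\end{proof}

We will repeatedly use the following consequence.
\begin{itemize}
\item[$(*)$] If $V_1$ and $V_2$ are distinct large pieces of $\sigma$ and $\gamma\in\phi(\partial V_1)\cap\phi(\partial V_2)$, then one side of $\gamma$ lies in $Y(V_1)$ and the other in $Y(V_2)$.
\end{itemize}

Let $c$ be an oriented nonseparating curve. A \emph{partner} of $c$ is a disjoint nonseparating curve $c'$ such that $c\cup c'$ has two pieces, both large. Let $L(c,c')$ and $R(c,c')$ be the pieces on the left and right of $c$.

\begin{lemma}\label{partners}
Any two partners of $c$ are joined by a sequence of partners in which consecutive terms are disjoint.
\end{lemma}

\begin{proof}
We use the method of Putman \cite{Putman}. Cut $S$ along $c$ and collapse the left and right boundary circles to marked points $c^+$ and $c^-$, obtaining a surface $S_c$. Call a partner \emph{standard} if its left side has genus two and no marked point but $c^+$. Every partner is disjoint from a standard one, and $\PMod(S_c)$ is transitive on the standard ones. Fix a standard partner $u$ and a disjoint partner $v$ whose left side $E$ has genus three and no marked point but $c^+$. Let $E'$ be the right side of $u$. Classes supported in $E$ fix $v$ and classes supported in $E'$ fix $u$. It therefore suffices to show that such classes generate $\PMod(S_c)$.

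Arrange the handles of $S_c$ in a row, so that $E$ contains the first three and $E'$ contains all but the first two. Place the marked points other than $c^+$ at the last handle. Once $c^+$ is forgotten, each of the usual twist generators \cite[Section 4.4]{FM} is supported in $E$ or $E'$. It remains to obtain the pushes of $c^+$. Those along loops in $E$ are supported in $E$. Conjugating the push along a nonseparating simple loop in the third handle by classes supported in $E'$, we obtain the pushes along a generating set of loops in $E'$. This completes the proof.
\end{proof}

Orient each $\gamma\in\phi(c)$ so that $Y(L(c,c'))$ is on its left. This does not depend on $c'$. Indeed, for disjoint partners $c'$ and $c''$, suitably ordered, $L(c,c')$ and $R(c,c'')$ are distinct pieces of $c\cup c'\cup c''$, so $(*)$ and Lemma \ref{partners} apply. More generally, suppose $V_1$ and $V_2$ are any large pieces on the left and right of $c$. Choose a partner with $L(c,c')\subseteq V_1$. By $(*)$, $Y(V_2)$ is on the right of $\gamma$, and hence $Y(V_1)$ is on its left. Reversing $c$ reverses $\gamma$.

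\begin{lemma}\label{overlap}
Let $a$ and $b$ be disjoint nonseparating curves. If $a\cup b$ does not separate $S$, or if $a$ and $b$ are partners, then $\phi(a)$ and $\phi(b)$ have no curve in common.
\end{lemma}

\begin{proof}
Suppose $\gamma$ belongs to both. In the first case, orient $a$ and $b$ arbitrarily. Their complement has genus at least four, so there is a curve $e$ such that $a\cup b\cup e$ has two large pieces, one on the left of both $a$ and $b$ and one on the right of both. Thus $a$ and $b$ give $\gamma$ the same orientation. This remains true after reversing $b$, which is absurd.

In the second case, one piece of $a\cup b$ has genus at least three. Divide it into a large piece bordering $a$ and a two-holed torus $U$, without marked points, bordering $b$. By $(*)$, the two large pieces account for both sides of $\gamma$. Lemma \ref{sides} gives a nonseparating curve $z$ of $U$ with $\gamma\in\phi(z)$. Since $a\cup z$ does not separate $S$, this contradicts the first case.
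\end{proof}

\begin{lemma}\label{linear}
There is a $\rho$-equivariant homomorphism $\tau:H_1(S;\Z)\to H_1(S';\Z)$ such that $\tau[c]=\sum_{\gamma\in\phi(c)}[\gamma]$ for every oriented nonseparating curve $c$.
\end{lemma}

\begin{proof}
Write $\tau(c)$ for the sum. It is equivariant and changes sign with the orientation of $c$. If $a$ and $b$ are partners, oriented to be homologous, then by $(*)$ and Lemma \ref{overlap} the oriented boundary of $Y(L(a,b))$ is $\phi(a)-\phi(b)$. So $\tau(a)=\tau(b)$. If $a$ and $b$ are disjoint and homologous but are not partners, then one of their pieces has genus at least four. They then have a common partner, and again $\tau(a)=\tau(b)$.

On a surface of genus at least three without marked points, any two homologous nonseparating curves are joined by a sequence of homologous curves with consecutive terms disjoint \cite{Putman}. The same follows with marked points, since moving a curve across one yields a disjoint curve. Thus $\tau$ is an odd function on primitive homology classes.

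Suppose $u,v$ is a basis of an isotropic summand of rank two. Represent $u$ and $v$ by disjoint curves $a$ and $b$, and choose $e$ as in the proof of Lemma \ref{overlap}. No two of $a,b,e$ together separate $S$. If $V_1$ is the piece on the left of $a$, the boundary of $Y(V_1)$ therefore gives
\begin{equation}\label{add}
\tau(u+v)=\tau(u)+\tau(v).
\end{equation}
Any two bases of a lattice differ by elementary moves. Hence on each isotropic summand $\tau$ is the restriction of a linear map.

Split $H_1(S;\Z)$ into orthogonal symplectic planes. Let $(u,w)$ and $(u',w')$ be symplectic bases of two different planes. Applying \eqref{add} to $u+u'$ and $w-w'$ gives
\[\tau(u+w)-\tau(u)-\tau(w)=\tau(u')-\tau(w')-\tau(u'-w').\]
The left side is thus independent of the symplectic basis $(u,w)$ of the first plane. It changes sign when we pass to $(-u,-w)$, so it vanishes. Hence $\tau$ is linear on each plane. Every primitive class lies in an isotropic summand spanned by primitive classes from these planes, so $\tau$ is linear.
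\end{proof}

\begin{lemma}\label{nonzero}
The homomorphism $\tau$ is nonzero.
\end{lemma}

\begin{proof}
Let $a$ and $a'$ be partners, oriented to be homologous. We claim that for each $\gamma\in\phi(a)$, the piece $W$ of $\phi(a\cup a')$ on the left of $\gamma$ has a boundary curve in $\phi(a')$. Assume this, and choose $a$ with $\phi(a)\neq\emptyset$. The claim also holds with $a$ and $a'$ exchanged, so we can walk on $S'$ indefinitely, crossing $\phi(a)$ and $\phi(a')$ alternately and always from right to left. Some piece is visited twice. This gives a loop with nonzero algebraic intersection with $\tau[a]$, as required.

Suppose the claim fails. Then $W$ is a piece of $\phi(a)$. Choose a subsurface $U\subset R(a,a')$ of genus two, with one boundary curve $x$ and no marked points. Since $W\subseteq Y(L(a,a'))$, the group $\Gamma_U$ acts trivially on $W$. Join $x$ to the left side of $a$ by a band in the complement of $a\cup U$. This produces a partner $b$ of $a$ such that $V=L(a,b)$ is the union of $U$ and a pair of pants bounded by $a$, $b$, and $x$.

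Let $W^+$ and $W^-$ be the pieces of $\phi(a\cup b)$ on the left and right of $\gamma$. We have $W^+\subseteq W$ and $W^-\subseteq Y(R(a,b))$, so $\Gamma_U$ acts trivially on both. In particular $T_x^k$ does, so they are also pieces of $\phi(\sigma)$, where $\sigma=a\cup b\cup x$. Lemma \ref{sides} gives $m(x,\gamma)=0$ and Lemma \ref{overlap} gives $m(b,\gamma)=0$. Therefore $\wh F^*D_\gamma=mD_a$ with $m>0$.

Let $Z\subset Q^k(S,\sigma)$ be the locus where $a$ and $b$ are pinched and $R(a,b)$ has a fixed marked complex structure. Thus $Z=Q^k(\wh V,x)$, where $\wh V=S_{2,2}$. Comparing conormal bundles gives a $\Gamma_U$-equivariant isomorphism
\[\wh F^*(L_{\gamma^+}\otimes L_{\gamma^-})^{k}\cong(L_{a^+}\otimes L_{a^-})^{m}\]
on $Z$, where $a^+$ is the branch in $\wh V$. The bundle $L_{a^-}$ is equivariantly trivial on $Z$. The left side is pulled back under the $\Gamma_U$-invariant map $Z\to\T(\wh W^+)\times\T(\wh W^-)$. By Theorem \ref{families}(a), this map is constant on $Z\cap D_x=\T(\wh U)$. Pulling back a local trivialization, we obtain an invariant, nowhere vanishing holomorphic section of $L_{a^+}^m$ on a $\Gamma_U$-invariant neighborhood of $Z\cap D_x$.

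The product of the translates of this section over $G_U/\Gamma_U$ is invariant under $G_U$, which is the stabilizer of $x$ in $\PMod(\wh V)$. It therefore descends to the orbifold $\overline{\mathcal M}_{2,2}$. There it trivializes a positive power $L_{a^+}^M$ near the divisor where the two marked points collide.

Now fix a smooth curve $C$ of genus two and pull back under $C\times C\to\overline{\mathcal M}_{2,2}$. The bundle $L_{a^+}$ becomes $\mathrm{pr}_1^*K_C(\Delta)$, where $\Delta$ is the diagonal. In a local coordinate $z$ on $C$, our section has the form
\[s(z_1,z_2)\left(\frac{dz_1}{z_1-z_2}\right)^M\]
with $s$ holomorphic and nowhere zero. If $w=h(z)$ is another coordinate, then
\[\frac{dw_1}{w_1-w_2}=\left(1+\frac{h''(z_2)}{2h'(z_2)}(z_1-z_2)+\cdots\right)\frac{dz_1}{z_1-z_2}.\]
So the functions $\theta=\frac2M\,\partial_1\log s|_\Delta$ transform by $\theta_z=\theta_wh'+h''/h'$. They define a holomorphic connection on $K_C$, which is impossible since $\deg K_C\neq0$ (cf \cite[Section 3]{Keel}). This proves the claim.
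\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
By Poincar\'e duality, regard $\tau$ as a map $H^1(S;\C)\to H^1(S';\C)$. It is a flat section of a polarized variation of Hodge structure of weight zero over the quasi-projective variety $\T(S)/\Gamma$. By the theorem of the fixed part \cite[Theorem 7.22]{Schmid}, its Hodge components are flat as well. The components of types $(1,-1)$ and $(-1,1)$ have nonzero kernel. They vanish, because $\Gamma$ acts irreducibly on $H^1(S;\C)$. Thus $\tau$ takes holomorphic one-forms to holomorphic one-forms. By irreducibility and Lemma \ref{nonzero}, $\tau$ is injective and multiplies the intersection form by a constant $d$. Comparing the norms of holomorphic forms shows that $d>0$.

Fix a point of $\T(S)$ whose underlying curve $C$ is not hyperelliptic, and let $C'$ underlie its image. Let $\mathcal Q$ and $\mathcal Q'$ be the cotangent spaces at these points, consisting of quadratic differentials with at most simple poles at the marked points. Let $F^*:\mathcal Q'\to\mathcal Q$ be the coderivative. For a holomorphic one-form $\omega\neq0$ on $C$, put $\omega'=\tau\omega$. The coderivative of the period map is multiplication of one-forms, so
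\[F^*(\omega'^2)=d\,\omega^2,\qquad \int_{C'}|\omega'|^2=d\int_C|\omega|^2.\]
The tangent vector $[\bar\omega/\omega]$ has Teichm\"uller norm one. Its image under $dF$ is thus represented by a Beltrami differential $\mu$ with $|\mu|\le1$. The displayed identities give $\int\mu\,\omega'^2=\int|\omega'|^2$, so $\mu=\bar\omega'/\omega'$. Consequently
\begin{equation}\label{pairing}
\int_{C'}q\,\frac{\bar\omega'}{\omega'}=\int_C(F^*q)\,\frac{\bar\omega}{\omega}\qquad\text{for all }q\in\mathcal Q'.
\end{equation}

Choose a basis $\omega_0,\dots,\omega_{g-1}$ of holomorphic one-forms. Let $\kappa=(\omega_j/\omega_0)_{j\geq1}$ and $\kappa'=(\omega'_j/\omega'_0)_{j\geq1}$. These are maps to $\C^{g-1}$, defined away from finite sets. For $q\in\mathcal Q'$ consider the finite complex measure
\[\nu_q=\kappa'_*\big(q\,\bar\omega_0'/\omega_0'\big)-\kappa_*\big((F^*q)\,\bar\omega_0/\omega_0\big).\]
Let $\ell$ be a nonzero linear form on $\C^{g-1}$. Taking $\omega=\ell(\omega_1,\dots,\omega_{g-1})-z\omega_0$ in \eqref{pairing} shows that the convolution of $\ell_*\nu_q$ with $\bar z/z$ vanishes. Since $\partial_{\bar z}^2(\bar z/z)=\pi\delta_0$, we get $\ell_*\nu_q=0$. As $\ell$ is arbitrary, the Fourier transform of $\nu_q$ vanishes, and $\nu_q=0$.

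For $q=\omega_0'^2$ this says $\kappa'_*|\omega_0'|^2=d\,\kappa_*|\omega_0|^2$. Comparing supports, and recalling that the canonical map of $C$ is an embedding, we find that $\kappa'=\kappa\circ p$ for a nonconstant holomorphic map $p:C'\to C$. Write $\omega_0'=h\,p^*\omega_0$ with $h$ meromorphic. The same identity says that the sum of $|h|^2$ over a general fiber of $p$ is $d$. So $h$ is a nonzero constant. The vanishing of $\nu_q$ now reads $F^*q=(\bar h/h)\,p_*q$. In particular, $p_*\mathcal Q'\subseteq\mathcal Q$.

We check that $p$ is a cover in our sense. Suppose $y\in C'$ is a ramification point or a marked point, and $p(y)$ is not marked. Let $\xi$ be a smooth vector field supported in a small disc about $p(y)$, holomorphic near $p(y)$ and nonzero there. Then $\bar\partial\xi$ annihilates $\mathcal Q$, so $p^*\bar\partial\xi$ annihilates $\mathcal Q'$. By Serre duality, $p^*\bar\partial\xi=\bar\partial\eta$ for a smooth vector field $\eta$ on $C'$ vanishing at the marked points. Now $dp(\eta)-\xi\circ p$ is a holomorphic section of the negative line bundle $p^*TC$, and it is nonzero at $y$. This is a contradiction.

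We have shown that at every nonhyperelliptic point, $F$ agrees with $F_p$ for some orientation-preserving cover $p$. There are countably many maps $F_p$. By Baire's theorem and analytic continuation, $F$ is one of them. Finally, every $f$ in some finite-index subgroup of $\Gamma$ has a lift $\tilde f\in\Mod_3(S')$ under $p$. The element $\tilde f^{-1}\rho(f)$ of $\Mod_3(S')$ fixes a point of $\T(S')$, so it is trivial.
\end{proof}

\section{The Case of Braid Groups}

In this section, $S$ has genus $g\geq6$. We show that a homomorphism defined on a finite-index subgroup of $P(S)$ virtually extends to $\Mod(S)$, where Proposition \ref{criterion} is available. Say that a homomorphism has \emph{rank at least three} if it is injective on a subgroup isomorphic to the fundamental group of a closed, orientable, aspherical three-manifold, such as $\Z^3$. This property passes to finite-index subgroups.

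\begin{lemma}\label{makeholo}
Let $\Pi<\Mod_3(S)$ have finite index in $\Mod(S)$ or in $P(S)$. In the first case let $\widetilde Z=\T(S)$. In the second, let $\widetilde Z$ be the fiber of $\T(S)\to\T(S_{g,0})$ over a fixed Riemann surface $C$. If $\rho:\Pi\to\Mod_3(S')$ has sufficiently large image and rank at least three, then there is an equivariant holomorphic or antiholomorphic map $\widetilde Z\to\T(S')$.
\end{lemma}

\begin{proof}
The quotient $Z=\widetilde Z/\Pi$ is a finite cover of moduli space or of a configuration space of $C$. It is smooth, quasi-projective, and aspherical. Choose a projective normal crossing compactification $\overline Z$ which maps to the Deligne--Mumford compactification. The local fundamental group at a boundary point consists of multitwists about the curves pinched there.

We claim that if $c$ is such a curve, then $\rho$ takes a power of $T_c$ to a multitwist. In the first case, apply Lemma \ref{central} to $G_V$, where $V$ is a piece of $c$ of genus at least two. In the second case, $c$ bounds a disc with marked points, because $C$ does not vary. Moving this disc and the remaining marked points gives a homomorphism $\pi_1(E)\to P(S)$. Here $E$ is the circle bundle, over a configuration space $\mathrm{Conf}_r(C)$, of tangent directions at the first point, and the central fiber class is sent to $T_c^{\pm1}$. The kernel of $H^2(C^r;\Q)\to H^2(\mathrm{Conf}_r(C);\Q)$ is spanned by the diagonals. Every nontrivial combination of diagonals has a nonzero K\"unneth component in some $H^1\otimes H^1$, so the Euler class of $E$ is rationally nonzero. Hence the fiber has finite order in $H_1(E;\Z)$, and Lemma \ref{central} proves the claim.

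It follows that each local fundamental group is sent to a group of commuting multitwists, which fixes a point of $\overline\T(S')$. Cover $\overline Z$ by finitely many small polydiscs $O_i$ and choose a subordinate smooth partition of unity. To each component of the preimage of $O_i$ in $\widetilde Z$, equivariantly assign a point of $\overline\T(S')$ fixed by its stabilizer. Taking weighted barycenters gives an equivariant map $u_0:\widetilde Z\to\overline\T(S')$. The barycenter of finitely many given points in a complete CAT(0) space is Lipschitz in the weights. By compactness, $u_0$ is Lipschitz for a smooth metric on $\overline Z$. It is then Lipschitz for a K\"ahler metric of Poincar\'e type on $Z$, which is complete and has finite volume.

Let $u_1:\widetilde Z\to\T(S')$ be any smooth equivariant map, and move $u_0$ a fraction $\epsilon$ of the way along the geodesic to $u_1$. If $\epsilon:Z\to(0,1)$ and its derivative decay fast enough, the result is a Lipschitz equivariant map into $\T(S')$. It has finite energy, so Theorem \ref{harmonic} provides a pluriharmonic map $u$.

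Let $H=\pi_1(M)$ be a three-manifold subgroup as in the definition of rank. The composite of $M\to\widetilde Z/H$ with the map to $\T(S')/\rho(H)$ induced by $u$ is a homotopy equivalence. It pulls some three-form back nontrivially, so $u$ has rank at least three somewhere. Thus $u$ is holomorphic or antiholomorphic.
\end{proof}

A \emph{simple push} is the push of a marked point along a nonseparating simple loop. It has the form $T_aT_{a'}^{-1}$, where $a$ and $a'$ are nonseparating.

\begin{prop}\label{braidprop}
Let $B<P(S)$ have finite index. Suppose $\rho:B\to\Mod(S')$ has sufficiently large image and rank at least three, and that a power of some simple push has image of infinite order. Then $\rho$ is induced by a cover.
\end{prop}

\begin{proof}
Since $P(S)$ is finitely generated, $B$ has a finite-index subgroup $B'<\Mod_3(S)$ which is normal in $\Mod(S)$ and satisfies $\rho(B')<\Mod_3(S')$. For every $f\in\Mod(S)$, the homomorphism $b\mapsto\rho(fbf^{-1})$ on $B'$ satisfies the hypotheses of Lemma \ref{makeholo}. So all of these homomorphisms are monodromies of holomorphic or antiholomorphic families over one fixed variety. By Theorem \ref{families}(c), they fall into finitely many conjugacy classes. Hence the group
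\[\{(f,f')\in\Mod(S)\times\Mod_3(S'):\ \rho(fbf^{-1})=f'\rho(b)f'^{-1}\text{ for all }b\in B'\}\]
projects onto a finite-index subgroup $\Gamma$ of $\Mod(S)$. The projection is injective, as $\rho(B')$ has finite centralizer. This group is therefore the graph of a homomorphism $\hat\rho:\Gamma\to\Mod_3(S')$ extending $\rho|_{B'}$.

Apply Lemma \ref{makeholo} to $\hat\rho$ on $\Gamma\cap\Mod_3(S)$. After reversing the orientation of $S'$ if necessary, we obtain an equivariant holomorphic map $\T(S)\to\T(S')$. If $T_aT_{a'}^{-1}$ is the given simple push, then a power of $T_a$ or of $T_{a'}$ has image of infinite order. By Proposition \ref{criterion}, some cover $p$ induces $\rho$ on a finite-index subgroup of $B$. For any $f\in B$, the cover $f^{-1}\circ p\circ\rho(f)$ also induces $\rho$ on a finite-index subgroup. It is isotopic to $p$ by Lemma \ref{unique}, so $p$ induces $\rho$ on all of $B$.
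\end{proof}

\begin{proof}[Proof of Theorem \ref{braid}]
The image is sufficiently large by Theorem \ref{ivanov}(c). Since $n\geq2$, pushing a disc that contains all the marked points embeds the fundamental group of the unit tangent bundle of $S$ in $P(S)$. So $\rho$ has rank at least three, and Proposition \ref{braidprop} applies.
\end{proof}

\section{The General Case}\label{general}

In this section, $S=S_{g,0}$ with $g\geq10$, $\Lambda$ is a subgroup of $\Mod(S)$, and $\rho:\Lambda\to\Mod(S')$ is injective. Put $\Lambda^0=\rho^{-1}(\Mod_3(S'))$.

For a triple $\alpha$, let $\Sigma_\alpha$ be the complement of the interiors of its handles. For disjoint triples, put $\Sigma_{\alpha\beta}=\Sigma_\alpha\cap\Sigma_\beta$. The group $B_\alpha$ consists of the elements of $G_{\Sigma_\alpha}$ which become trivial when the three boundary circles are capped with discs. It is a central extension
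\[1\to\Z^3\to B_\alpha\to P(\wh\Sigma_\alpha)\to1.\]
Call $\alpha$ \emph{admissible} if $B_\alpha^0=B_\alpha\cap\Lambda^0$ has finite index in $B_\alpha$.

The plan is as follows. Theorem \ref{braid} gives a subsurface of $S'$ which covers $\wh\Sigma_\alpha$. By pushing a second triple $\beta$, we show that this cover continues across the handles of $\alpha$. Going back and forth between $\alpha$ and $\beta$ produces a closed surface inside $S'$, which has to be all of $S'$. Finally, we show that the resulting cover does not change when the triples are exchanged one at a time.

For an admissible triple $\alpha$, a \emph{sheet over $\alpha$} is a pair $(W,q)$ with the following properties: $W$ is an active piece of $\rho(B_\alpha^0)$, the action on $W$ factors through the image of $B_\alpha^0$ in $P(\wh\Sigma_\alpha)$, and it is induced by the cover $q:\wh W\to\wh\Sigma_\alpha$. At this stage, $W$ may contain marked points of $S'$, and some preimages of marked points under $q$ may be unmarked. Sheets are natural: if $f\in\Lambda$, then $(\rho(f)W,\ f\circ q\circ\rho(f)^{-1})$ is a sheet over $f\alpha$.

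\begin{lemma}\label{exists}
There is a sheet over every admissible triple $\alpha$.
\end{lemma}

\begin{proof}
Let $B$ be the image of $B_\alpha^0$ in $P(\wh\Sigma_\alpha)$. It is torsion-free and sufficiently large. By Theorem \ref{ivanov}(c), its nontrivial normal subgroups are nonabelian, and the commutator of any two of them is nontrivial.

For each piece $W$ of the canonical multicurve of $\rho(B_\alpha^0)$, let $K_W$ be the kernel of the action on $W$. The intersection of the $K_W$ embeds in a group of multitwists about this multicurve, so it is abelian. If every $K_W$ had nontrivial image in $B$, then their iterated commutator would lie in this intersection and have nonabelian image. Hence some $K_W$ is contained in the central $\Z^3$. The action on this $W$ is irreducible and not virtually cyclic, so it is sufficiently large, and the center acts trivially. It descends to an irreducible injective homomorphism on $B$. Now apply Theorem \ref{braid}.
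\end{proof}

\begin{lemma}\label{continue}
Let $\alpha$ and $\beta$ be disjoint admissible triples, and let $(W,q)$ be a sheet over $\alpha$. Let $W_0$ be a component of the preimage under $q$ of the complement of the handles of $\beta$. Then there is a sheet $(W',q')$ over $\beta$ such that $W_0$ is a component of the preimage under $q'$ of the complement of the handles of $\alpha$. Moreover, the covers $q_0,q_0':\wh W_0\to\wh\Sigma_{\alpha\beta}$ given by $q$ and $q'$ are isotopic.
\end{lemma}

\begin{proof}
The boundary curves of the handles of $\beta$ lift to a multicurve in $W$, since all the resulting pieces have positive genus. Note that under $q_0$, every preimage of the three points of $\wh\Sigma_{\alpha\beta}$ coming from $\beta$ is marked.

Let $D<B_\beta$ consist of the elements of $G_{\Sigma_{\alpha\beta}}$ which become trivial when the three boundary circles from $\beta$ are capped with discs. Put $D^0=D\cap\Lambda^0$. Its image $K$ in $\PMod(\wh\Sigma_{\alpha\beta})$ has finite index in the kernel of forgetting the points from $\beta$. The group $D^0$ preserves $\alpha$, so $\rho(D^0)$ preserves $W$ by Theorem \ref{ivanov}. By naturality of sheets and Lemma \ref{unique}, the action of $D^0$ on $W$ is induced by $q$. Hence $D^0$ preserves $W_0$. Lifts of the identity have finite order, so the action on $W_0$ factors through $K$. It is induced by $q_0$.

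The genus of $\wh\Sigma_{\alpha\beta}$ is at least three. Choose simple pushes $T_{a_i}T_{a_i'}^{-1}$ of the three points from $\beta$, along disjoint loops whose union does not separate. The components of the preimages of the six curves $a_i,a_i'$ are essential and pairwise nonisotopic in $\wh W_0$. Indeed, each complementary component has either at least six boundary circles, or at least two boundary circles and a marked point. So suitable powers of these pushes generate a copy of $\Z^3$ acting faithfully on $W_0$. By Lemma \ref{unique}, $D^0$ acts irreducibly on $W_0$. Thus $W_0$ is an active piece of $\rho(D^0)$.

The canonical multicurve of $\rho(B_\beta^0)$ is invariant under $\rho(D^0)$, so $W_0$ lies in one of its pieces $W'$. The action of $B_\beta^0$ on $W'$ contains $\Z^3$. It is therefore sufficiently large, and factors through the image of $B_\beta^0$ in $P(\wh\Sigma_\beta)$. The three pushes verify the remaining hypotheses of Proposition \ref{braidprop}, which gives a sheet $(W',q')$.

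Cut $W'$ along the preimage of the boundary curves of the handles of $\alpha$. The group $D^0$ acts trivially on the pieces over these handles. On each other piece it acts by lifts of $K$, hence trivially or irreducibly by Lemma \ref{unique}. So the active piece $W_0$ is one of these other pieces, and the action of $K$ on it is induced by both $q_0$ and $q_0'$.

Finally, $K$ contains a positive power of the twist about a curve bounding a disc with two of the points from $\beta$. A power of its lift under $q_0$ is a nontrivial multitwist, all of whose exponents are positive or all negative according to the effect of $q_0$ on orientation. Hence $q_0'$ has the same effect on orientation, and Lemma \ref{unique} shows that $q_0$ and $q_0'$ are isotopic.
\end{proof}

Keep the notation of the lemma. Under $q_0'$, every preimage of a point from $\alpha$ is a collapsed boundary circle of $W_0$. The same is then true for $q_0$. Letting $W_0$ vary, we conclude that $W$ contains no marked points of $S'$ and that $q$ comes from an unbranched covering of compact surfaces $W\to\Sigma_\alpha$. The argument with signs in the last paragraph of the proof now applies to $q$ as well, so by Lemma \ref{unique} the piece $W$ determines $q$ up to isotopy. Realize the sheets over $\alpha$ as disjoint compact subsurfaces of $S'$, and let
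\[q_\alpha:X_\alpha\to\Sigma_\alpha\]
be their union.

Suppose $p$ and $p'$ are unbranched coverings from subsurfaces of $S'$ to subsurfaces of $S$ containing $E$. We say that they \emph{agree over $E$} if there is a homeomorphism $h:p^{-1}(E)\to p'^{-1}(E)$ with $p'\circ h=p$ which is isotopic in $S'$ to the inclusion.

\begin{lemma}\label{glue}
Let $E_1$ and $E_2$ be the complements in $S$ of two nonempty sets of handles, all mutually disjoint. If unbranched covers $p,p':S'\to S$ agree over $E_1$ and over $E_2$, then they are isotopic.
\end{lemma}

\begin{proof}
Let $h_1$ and $h_2$ be the given homeomorphisms. Over $E_1\cap E_2$, the map $h_1^{-1}h_2$ is a deck transformation which is isotopic in $S'$ to the inclusion. The components of $p^{-1}(E_1\cap E_2)$ are disjoint essential subsurfaces of negative Euler characteristic. So this deck transformation preserves each component and is the identity on it. Thus $h_1$ and $h_2$ combine to a homeomorphism $h$ of $S'$ with $p'\circ h=p$.

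Every piece of $p^{-1}(\partial E_1)$ lies over $E_1$ or $E_2$, so $h$ acts trivially on it. Hence $h$ is a multitwist about $p^{-1}(\partial E_1)$. By symmetry, it is a multitwist about $p^{-1}(\partial E_2)$. These multicurves have no curve in common, so $h$ is isotopic to the identity.
\end{proof}

\begin{prop}\label{global}
If $\alpha$ and $\beta$ are disjoint admissible triples, then $S'$ has no marked points, and there is an unbranched cover $p_{\alpha\beta}:S'\to S$ which agrees with $q_\alpha$ over $\Sigma_\alpha$ and with $q_\beta$ over $\Sigma_\beta$. It is unique up to isotopy. If $\delta$ is an admissible triple disjoint from both $\alpha$ and $\beta$, then $p_{\alpha\delta}$ is isotopic to $p_{\alpha\beta}$.
\end{prop}

\begin{proof}
Apply Lemma \ref{continue} in both directions. It matches the components of $q_\alpha^{-1}(\Sigma_{\alpha\beta})$ with those of $q_\beta^{-1}(\Sigma_{\alpha\beta})$, together with their covering maps, up to isotopy. Since the components are disjoint essential subsurfaces, a single ambient isotopy accomplishes this. We may therefore assume that the two preimages are the same subsurface $X_0$ and that $q_\alpha=q_\beta$ on it.

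Glue abstract copies of $X_\alpha$ and $X_\beta$ along $X_0$. The result $X$ is an unbranched covering space of $\Sigma_\alpha\cup\Sigma_\beta=S$, and it is nonempty by Lemma \ref{exists}. The two inclusions define a map $j:X\to S'$. The interiors of $X_\alpha$ and $X_\beta$ cover the closed surface $X$, so $j$ is a local homeomorphism and hence a covering map. Its image contains no marked points, so $S'$ has none. A point of $X_0$ has a single preimage under $j$, so $j$ is a homeomorphism. This gives $p_{\alpha\beta}$, and Lemma \ref{glue} gives uniqueness.

The covers $p_{\alpha\beta}$ and $p_{\alpha\delta}$ agree over $\Sigma_\alpha$. They also agree over $\Sigma_{\beta\delta}$, because $q_\beta$ and $q_\delta$ do. By Lemma \ref{glue} they are isotopic.
\end{proof}

Theorem \ref{six} is the first assertion of Proposition \ref{global}. We now turn to the main theorem.

\begin{proof}[Proof of Theorem \ref{main}]
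Write $S$ as the boundary of a ball with $g$ solid tori attached along discs. These give $g$ disjoint \emph{standard} handles. If $\Lambda$ contains a finite-index subgroup of $\mathcal I(S)$, put $G=\Mod(S)$. Otherwise take this handlebody to be the one defining $\mathcal H(S)$, and put $G=\mathcal H(S)$.

Every $G$-translate of a triple of standard handles is admissible. In the first case this holds because $B_\alpha<\mathcal I(S)$ for every $\alpha$. In the second, a motion of the attaching discs extends over a collar in the remaining handlebody, so $B_\alpha<\mathcal H(S)$.

Fix $f\in G$. We claim that $p_{f\alpha,f\beta}$ is the same, up to isotopy, for all disjoint standard triples $\alpha$ and $\beta$. Any two such pairs of triples are related by replacing one handle at a time with an unused one. If $\beta'$ is obtained from $\beta$ in this way, then $\alpha$, $\beta$, and $\beta'$ involve seven handles. Since $g\geq10$, there is a standard triple $\delta$ disjoint from all of them. Proposition \ref{global} shows that $p_{f\alpha,f\beta}$ and $p_{f\alpha,f\beta'}$ are both isotopic to $p_{f\alpha,f\delta}$. This proves the claim. Call the resulting cover $p_f$.

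The group $G$ is generated by elements $s$, each of which takes at least six of the standard handles to standard handles. For $\Mod(S)$, use the Lickorish twists \cite[Section 4.4]{FM}, each of which meets at most two handles. For $\mathcal H(S)$, use Suzuki's generators \cite{Suzuki}, each of which either permutes the handles or is the identity on all but two. For such a generator, the claim shows that $p_{fs}$ is isotopic to $p_f$. By induction, every $p_f$ is isotopic to $p=p_1$.

For $f\in\Lambda$, naturality of sheets and the uniqueness in Proposition \ref{global} show that $p_f$ is isotopic to $f\circ p\circ\rho(f)^{-1}$. Hence $p$ induces $\rho$.

Suppose $p'$ is another cover inducing $\rho$, and let $\alpha$ be a standard triple. On each component of $p'^{-1}(\Sigma_\alpha)$, the group $B_\alpha^0$ acts with infinite image, and so irreducibly by Lemma \ref{unique}. It acts trivially on the components over the handles of $\alpha$. The components over $\Sigma_\alpha$ are therefore exactly the sheets over $\alpha$, and $p'$ agrees with $q_\alpha$ there. By Proposition \ref{global}, $p'$ is isotopic to $p$.
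\end{proof}

It remains to deduce the corollaries.

\begin{proof}[Proof of Corollary \ref{embed}]
The conditions are necessary by Theorem \ref{main} and multiplicativity of the Euler characteristic. A lift of a pseudo-Anosov map under an unbranched cover is pseudo-Anosov, which gives the last assertion.

Conversely, choose an unbranched cover $S'\to S$ of degree $(h-1)/(g-1)$. The classes having a lift in $\Mod_3(S')$ form a finite-index subgroup of $\Mod(S)$. This lift is unique, since deck transformations have finite order, so lifting is a homomorphism. It is injective, because an automorphism of $\pi_1(S)$ which fixes a finite-index subgroup pointwise is trivial (cf \cite{ALS}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{arcs}]
The group $P(S)$ acts faithfully on $\mathcal A(S)$, so $\rho$ is injective. By Theorem \ref{braid}, it is induced by a cover $p$. Shrink $B$ so that $\rho(B)<\Mod_3(S')$. Let $N$ be a disc neighborhood of $a$ and $V$ its complement. The essential components of $p^{-1}(\partial N)$ give a multicurve, which is nonempty because $\rho$ does not kill a power of $T_{\partial N}$.

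Each component of $p^{-1}(V)$, together with some discs containing at most one marked point, forms a piece $W$ of this multicurve. The stabilizer of $a$ in $B$ acts on $W$ through a finite-index subgroup of $P(\wh V)$, and this action is induced by a cover $\wh W\to\wh V$. At least one preimage of the point corresponding to $N$ is marked. A simple push of that point therefore has a power which lifts to a nontrivial multitwist. By Lemma \ref{unique}, the action on $W$ is infinite and irreducible, so the invariant arc $\lambda(a)$ does not meet $W$ essentially. As this holds for every such $W$, the arc $\lambda(a)$ can be isotoped into $p^{-1}(N)$.
\end{proof}

\end{document}
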